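# Small-time global exact controllability of the KdV–KdV Boussinesq system with one boundary control, at every length

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Boussinesq system of KdV–KdV type on $(0,L)$ can be steered between any two $L^2$ states, in any positive time and for every $L>0$, by a single Neumann boundary control. Exact controllability was previously known for small states and noncritical lengths. Our control emits high-frequency wave packets whose resonant collisions act as a force in the interior of the interval.

## 1. Introduction

We consider the Boussinesq system of Bona, Chen and Saut [2],

$$
\eta_t+v_x+v_{xxx}+(\eta v)_x=0,\qquad v_t+\eta_x+\eta_{xxx}+vv_x=0,\qquad 0<x<L, \tag{1.1}
$$

with the five homogeneous boundary conditions

$$
\eta(t,0)=\eta(t,L)=v(t,0)=v(t,L)=\eta_x(t,0)=0 \tag{1.2}
$$

and the single control $v_x(t,L)=g(t)$.

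**Known results.** Capistrano-Filho, Pazoto and Rosier [6, Theorem 1.1] proved that any two *sufficiently small* states in $L^2(0,L)^2$ can be joined in any time $T>0$, provided that

$$
L\notin\mathcal N:=\Big\{\tfrac{2\pi}{\sqrt3}\sqrt{k^2+kl+l^2}:\ k,l\in\mathbb N^*\Big\}.
$$

They also showed that the linearized system is not controllable when $L\in\mathcal N$. To our knowledge, this is still the best controllability result for (1.1)–(1.2). The later papers [3, 4, 5] concern stabilization of the linearized system or of small solutions.

More is known for the scalar KdV equation with one Neumann control.

- Small-time local controllability holds for $L\notin\mathcal N$ (Rosier [18]).
- Critical lengths were studied by power series expansions in [7, 8, 11], and obstructions in small time were found in [12, 17].
- A recent preprint of Zhuo and Liu [19] shows that, for $L\in2\pi\mathbb N^*$, local controllability fails in every time even with unrestricted controls. This contradicts a claim of [11].

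Chapouly [9] obtained global controllability of KdV with additional controls, one of them interior. We use none of these results.

**The new result.** We remove both hypotheses of [6, Theorem 1.1].

**Theorem 1.** *Let $L>0$ and $T>0$ be arbitrary. For all $(\eta^0,v^0),(\eta^1,v^1)\in L^2(0,L)^2$, there exist a control $g\in L^2(0,T)$ and a solution*

$$
(\eta,v)\in C([0,T];L^2(0,L)^2)\cap L^2(0,T;H^1_0(0,L)^2)
$$

*of (1.1)–(1.2), with $v_x(\cdot,L)=g$, such that $(\eta,v)(0)=(\eta^0,v^0)$ and $(\eta,v)(T)=(\eta^1,v^1)$.*

As in [6], the control has the form $g=-\eta_x(\cdot,L)+u$ with $u\in L^2(0,T)$, and the solution is uniquely determined by $u$ and the initial state. We give no bound on the control. In particular, at critical lengths we do not claim that small states can be joined by small controls.

**Method.** The system carries waves in both directions. Unlike KdV, it therefore has nontrivial four-wave resonances. We send in packets of amplitude and wavenumber of order $h^{-1}$ for a time of order $h^2$. Their collision displaces the state by an amount of order $h$ (Sections 3 and 4). Such displacements decrease a weighted energy at any prescribed rate (Section 5). They also supply the directions missed by the linearized system (Section 6).

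The dissipative feedback and the multiplier in Section 2 come from [6]. The packets are built by weakly nonlinear geometric optics (see [15]). The use of large, fast controls to create new directions is in the spirit of Coron's return method [10] and of Agrachev and Sarychev [1]. The maximality argument in Section 5 is in the spirit of Ekeland [13]. The finite-dimensional fixed-point reduction in Section 6 follows the pattern of [7, 11].

## 2. Preliminaries

All function spaces consist of $\mathbb R^2$-valued functions on $(0,L)$, unless stated otherwise. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product. For $U=(\eta,v)$ and $\tilde U=(\tilde\eta,\tilde v)$, set

$$
JU=(v,\eta),\qquad \Sigma U=(\eta,-v),\qquad Q(U,\tilde U)=\tfrac12(\eta\tilde v+\tilde\eta v,\ v\tilde v),
$$

$$
\mathcal L=\partial_t+J(\partial_x+\partial_x^3),\qquad \mathcal P(U)=\mathcal LU+\partial_xQ(U,U).
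$$

Then (1.1) reads $\mathcal P(U)=0$. Let $\mathcal X_T=C([0,T];L^2)\cap L^2(0,T;H_0^1)$. The inequality $\|U\|_\infty^2\le C\|U\|\|U_x\|$ on $H^1_0$ gives

$$
\|\partial_xQ(U,\tilde U)\|_{L^1(0,T;L^2)}\le CT^{1/4}\|U\|_{\mathcal X_T}\|\tilde U\|_{\mathcal X_T}. \tag{2.1}
$$

### 2.1. Solutions

Let $f\in L^1(0,T;L^2)$. We say that $U\in\mathcal X_T$ solves $\mathcal LU=f$ and (1.2), with traces $g=v_x(\cdot,L)$ and $\ell=\eta_x(\cdot,L)$ in $L^2(0,T)$, if

$$
\tfrac{d}{dt}\langle U,\Phi\rangle=\langle U,J(\Phi'+\Phi''')\rangle+\langle f,\Phi\rangle+g\,\theta'(L)+\ell\,\psi'(L) \tag{2.2}
$$

for all $\Phi=(\theta,\psi)\in H^3\cap H_0^1$ with $\theta'(0)=0$. Solutions of (1.1)–(1.2) correspond to $f=-\partial_xQ(U,U)$. They can be concatenated in time.

We have $\Sigma J\Sigma=-J$ and $Q(\Sigma U,\Sigma U)=-\Sigma Q(U,U)$. Hence solutions of (1.1)–(1.2) are preserved by the time reversal

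$$
U(t)\longmapsto \Sigma U(T-t). \tag{2.3}
$$

We call $u=g+\ell$ the *input*. Let $A=-J(\partial_x+\partial_x^3)$, with domain

$$
D(A)=\{U\in H^3\cap H_0^1:\ \eta_x(0)=0,\ \eta_x(L)+v_x(L)=0\}.
$$

By [6, Proposition 4.1 and its proof, with $\alpha=1$], $A$ generates a contraction semigroup $S(t)$ on $L^2$, and $A^*=\Sigma A\Sigma$. Thus $S(t)^*=\Sigma S(t)\Sigma$.

Put $w(x)=I+\frac{x}{2L}J$ and $E(U)=\langle wU,U\rangle$, so that $\frac12\|U\|^2\le E(U)\le\frac32\|U\|^2$. For classical solutions of $\mathcal LU=f$ and (1.2), integration by parts gives

$$
\frac d{dt}E(U)+\frac3{2L}\|U_x\|^2+\frac14(\ell-g)^2=\frac1{2L}\|U\|^2+\frac34u^2+2\langle f,wU\rangle. \tag{2.4}
$$

Classical solutions exist for smooth compactly supported data, by lifting the boundary condition. By (2.4) and density, all data $U^0\in L^2$, $u\in L^2(0,T)$ and $f\in L^1(0,T;L^2)$ give a solution

$$
U(t)=S(t)U^0+\mathcal K_tu+\int_0^tS(t-t')f(t')\,dt',
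$$

where $\mathcal K_t$ is the input-to-state map. The solution in $\mathcal X_T$ and its traces in $L^2(0,T)$ depend boundedly on the data, and (2.4) holds in integrated form. Uniqueness follows from (2.2) with $\Phi\in D(A^*)$.

By (2.1) and the contraction principle, the nonlinear problem with given $(U^0,u)$ has a unique local solution. The existence time and the bound in $\mathcal X_T$ are uniform for bounded data, and the solution continues as long as $\|U(t)\|$ stays bounded. The data whose solution exists on a given interval $[0,T]$ form an open set, on which the solution map is $C^1$.

### 2.2. Smoothing

**Lemma 2.** *For $0<t\le1$ we have $\|S(t)\phi\|_{H^3}\le Ct^{-3/2}\|\phi\|$. Moreover, for $m\in\{0,1\}$ and $\phi\in H_0^m$, where $H^0_0=L^2$,*

$$
\|\partial_xS(t)^*\phi\|\le Ct^{\frac m2-\frac12}\|\phi\|_{H^m},\qquad 
\|\partial_xS(t)^*\phi\|_\infty\le Ct^{\frac m2-\frac34}\|\phi\|_{H^m}. \tag{2.5}
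$$

*Proof.* Let $\phi\in D(A)$ and $U=S(t)\phi$. The function $n(t)=\|U_t(t)\|$ is nonincreasing. Applying (2.4) to $U$ and to $U_t$ gives

$$
\int_{t/2}^t\|U\|_{H^1}^2\le C\|\phi\|^2,\qquad \int_{t/2}^t\|U_t\|_{H^1}^2\le Cn(t/2)^2.
$$

The equation gives $\|U\|_{H^4}\le C(\|U_t\|_{H^1}+\|U\|_{H^1})$. Since $\|U\|_{H^3}\le C\|U\|_{H^1}^{1/3}\|U\|_{H^4}^{2/3}$, Hölder's inequality yields

$$
t\,n(t)^2\le C\|\phi\|^{2/3}\big(n(t/2)+\|\phi\|\big)^{4/3}.
$$

The finite number $n_*=\sup_{t\le1}t^{3/2}n(t)$ therefore satisfies $n_*^2\le C\|\phi\|^{2/3}(n_*+\|\phi\|)^{4/3}$. Hence $n_*\le C\|\phi\|$. The graph norm of $A$ is equivalent to the $H^3$ norm, so the first claim follows by density. It implies $\|S(t)\phi\|_{H^1}\le Ct^{-1/2}\|\phi\|$.

The maps $S(t):H_0^3\to H^3$ are uniformly bounded, and $[L^2,H_0^3]_{1/3}=H_0^1$ by [16, Chapter 1, Theorem 11.6]. Interpolation gives

$$
\|S(t)\phi\|_{H^1}+t\|S(t)\phi\|_{H^3}\le C\|\phi\|_{H^1}\qquad(\phi\in H_0^1).
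$$

Now use $\|\phi_x\|_\infty\le C\|\phi\|_{H^1}^{3/4}\|\phi\|_{H^3}^{1/4}$ and $S^*=\Sigma S\Sigma$. ∎

In particular, for $t>0$ the operator $S(t)$ maps into $D(A)$, is compact, and is norm-continuous in $t$. By duality, for $G\in H^1$ and $0<t\le 1$,

$$
\|S(t)\partial_xG\|\le C\min\big(t^{-1/2}\|G\|,\ t^{-3/4}\|G\|_{L^1}\big). \tag{2.6}
$$

We use Gronwall's lemma in the following form [14, Lemma 7.1.1]. Suppose that $y\ge0$ is bounded on $(0,T]$, that $0\le p<1$, and that

$$
y(t)\le at^{-p}+b\int_0^t(t-t')^{-3/4}y(t')\,dt'.
$$

Then $y(t)\le Cat^{-p}$, where $C$ depends only on $p$ and on upper bounds for $b$ and $T$.

**Lemma 3.** *Suppose that the solution $U$ with data $(U^0,u)$ exists on $[0,T]$, and that $U_n^0\rightharpoonup U^0$ weakly in $L^2$. Then, for large $n$, the solution $U_n$ with data $(U_n^0,u)$ exists on $[0,T]$, and $U_n(T)\to U(T)$ strongly.*

*Proof.* The solutions are uniformly bounded on a common interval $[0,t_0]$ with $t_0\le1$. There, by (2.6),

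$$
\|(U_n-U)(t)\|\le\|S(t)(U_n^0-U^0)\|+C\int_0^t(t-t')^{-3/4}\|(U_n-U)(t')\|\,dt'.
$$

The first term tends to zero for $t>0$, by compactness. The lemmas of Fatou and Gronwall give $\limsup_n\|(U_n-U)(t)\|=0$ on $(0,t_0]$. Continuous dependence on $[t_0,T]$ finishes the proof. ∎

## 3. Pulses that create an interior force

Write $r(x)=\min(x,L-x)$.

**Proposition 4.** *There is a set $\mathcal F\subset C^\infty([0,L];\mathbb R^2)$, invariant under multiplication by real numbers, with the following properties.*

*(a) No nonzero continuous function is orthogonal in $L^2$ to all of $\mathcal F$.*

*(b) Let $F_1,\dots,F_n\in\mathcal F$, and put $F_\lambda=\sum\lambda_iF_i$ for $\lambda\in\mathbb R^n$, $|\lambda|\le1$. There are $R,M>0$ such that, for every $B\in C_c^\infty(0,L)$ and every $h>0$ small enough depending on $B$, there are functions*

$$
W=W_{h,\lambda}\in C_c^\infty\big((0,Rh^2)\times[0,L]\big),
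$$

*polynomial in $\lambda$, which satisfy (1.2), the bound $|W|\le M/h$, and*

$$
\mathcal P(B+W)-\mathcal P(B)=\rho^{\rm i}+\rho^{\rm b}.
$$

*The residuals vanish for $t\notin(0,Rh^2)$. Uniformly in $\lambda$, they satisfy*

$$
|\rho^{\rm i}|\le C_Bh^{-1},\qquad |\rho^{\rm b}|\le C_Bh^{-2}e^{-r(x)/h^{2/3}}, \tag{3.1}
$$

$$
h^{-1}\int\rho^{\rm i}\,dt\rightharpoonup F_\lambda\quad\text{weakly in }L^2\text{ as }h\to0. \tag{3.2}
$$

It will be essential that $R$ and $M$ do not depend on $B$. The rest of this section proves the proposition.

### 3.1. Profiles

Introduce the variables $s=t/h^2$, $\Theta=t/h^3$ and $X=x/h$. A *profile* is a real-valued finite sum

$$
V(s,x,\Theta,X)=\sum_{\mu=(\omega,\xi)\in\mathbb R^2}[V]_\mu(s,x)\,e^{i(\omega\Theta+\xi X)}
$$

with smooth coefficients. On profiles, $\mathcal L$ acts as $h^{-3}\mathcal L_0+h^{-2}\mathcal L_1+h^{-1}\mathcal L_2+\mathcal L_3$, where

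$$
\mathcal L_0=\partial_\Theta+J\partial_X^3,\quad 
\mathcal L_1=\partial_s+3J\partial_X^2\partial_x,\quad 
\mathcal L_2=J\partial_X(3\partial_x^2+1),\quad 
\mathcal L_3=J(\partial_x+\partial_x^3).
$$

We seek $V=h^{-1}V_0+V_1+hV_2$ such that

$$
\mathcal L_0V_0=\mathcal L_1V_0=0,\qquad \mathcal L_0V_1+\partial_XQ(V_0,V_0)=0, \tag{3.3}
$$

$$
\mathcal L_0V_2+\mathcal L_1V_1+\mathcal L_2V_0+2\partial_XQ(V_0,V_1)+\partial_xQ(V_0,V_0)=0. \tag{3.4}
$$

Then $\mathcal P(V)=h^{-1}\mathcal R+O(1)$, where

$$
\mathcal R=\mathcal L_1V_2+\mathcal L_2V_1+\mathcal L_3V_0+\partial_X\big(2Q(V_0,V_2)+Q(V_1,V_1)\big)+2\partial_xQ(V_0,V_1). \tag{3.5}
$$

For $\sigma=\pm1$, let $e_\sigma=(\sigma,1)$. These two vectors are orthogonal, and

$$
Je_\sigma=\sigma e_\sigma,\qquad Q(e_\sigma,e_{\sigma'})=\tfrac12(\sigma+\sigma',1).
$$

The trilinear form $\mathsf T(U,U',U'')=JU\cdot Q(U',U'')$ is symmetric. Dot products are extended bilinearly to $\mathbb C^2$.

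The symbol of $\mathcal L_0$ is $i(\omega-\xi^3J)$. Each $\mu\neq0$ is of one of two kinds.

- It is *regular* if $\omega^2\ne\xi^6$. The symbol is then invertible.
- It is *characteristic* if $\mu=(\sigma\xi^3,\xi)$ with $\xi\ne0$. The symbol then has kernel $\mathbb Ce_\sigma$ and range $\mathbb Ce_{-\sigma}$. We write $\sigma_\mu,\xi_\mu,e_\mu$ for $\sigma,\xi,e_\sigma$.

**A sum of two characteristic phases is never characteristic.** Indeed, if three nonzero real numbers sum to zero, the largest modulus is the sum of the other two. Its cube then exceeds the sum of their cubes.

### 3.2. The interior expansion

Let $d$ be the real root of $d^3+3d=1$. It is irrational, and $\frac3{10}<d<\frac13$. Put $\alpha=1+d$ and $\beta=1-d$. Then

$$
\alpha+\beta=2,\qquad \alpha^3-\beta^3=2,\qquad \alpha^3+\beta^3>2. \tag{3.6}
$$

Given $f_1,f_\alpha,f_\beta\in C_c^\infty(\mathbb R;\mathbb C)$, define

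$$
V_0=\sum_{k\in\{1,\alpha,\beta\}}e^{ik^3\Theta}\Big[f_k\big(s+\tfrac{x}{3k^2}\big)e^{i(kX-\pi/3)}e_++f_k\big(s-\tfrac{x}{3k^2}\big)e^{-i(kX-\pi/3)}e_-\Big]+\text{c.c.} \tag{3.7}
$$

This describes three packets moving left, together with their reflections at $x=0$.

Let $\Lambda=-\Lambda$ be the set of the twelve characteristic phases with $|\xi|\in\{1,\alpha,\beta\}$. Write $[V_0]_\nu=a_\nu e_\nu$ for $\nu\in\Lambda$, and put $a_\mu=0$ for $\mu\notin\Lambda$. We have

$$
(\partial_s-3\sigma_\nu\xi_\nu^2\partial_x)a_\nu=0, \tag{3.8}
$$

so $\mathcal L_0V_0=\mathcal L_1V_0=0$. Define $V_1$ by

$$
\begin{aligned}
[V_1]_\mu&=\frac{\xi(\omega+\xi^3J)}{\xi^6-\omega^2}\,[Q(V_0,V_0)]_\mu &&(\mu\text{ regular}),\\
[V_1]_0&=B-\sum_{\nu\in\Lambda}\frac{|a_\nu|^2}{3\sigma_\nu\xi_\nu^2}\,Q(e_\nu,e_\nu),\\
[V_1]_\mu&=b_\mu e_\mu &&(\mu\text{ characteristic}).
\end{aligned} \tag{3.9}
$$

Since $Q(V_0,V_0)$ has no characteristic phase, (3.3) holds for any choice of the $b_\mu$. By (3.8), the coefficient of (3.4) at $\mu=0$ vanishes.

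At a characteristic phase $\mu$, the $e_\mu$-component of (3.4) is

$$
(\partial_s-3\sigma_\mu\xi_\mu^2\partial_x)b_\mu=-i\sigma_\mu\xi_\mu G_\mu,\qquad 
G_\mu=(3\partial_x^2+1)a_\mu+[\mathsf T(e_\mu,V_0,V_1)]_\mu. \tag{3.10}
$$

By the observation ending Section 3.1, $G_\mu$ involves none of the $b$'s. It has compact support in $\mathbb R\times[0,L]$, and it vanishes unless $\mu\in\Lambda+\Lambda+\Lambda$. We solve (3.10) with $b_\mu(s,0)=0$. The transport speed is nonzero, so $b_\mu$ has compact support.

In Section 3.4 we will add to the $b_\mu$ finitely many compactly supported solutions of the homogeneous transport equations. Section 3.3 is unaffected by these additions. Once they are made, we solve the remaining components of (3.4) algebraically for $V_2$, taking $[V_2]_0=0$.

### 3.3. The mean force

By (3.5),

$$
F(x):=\int_{\mathbb R}[\mathcal R]_0\,ds=2\partial_x\int[Q(V_0,V_1)]_0\,ds=\sum_{\nu\in\Lambda}(2\sigma_\nu,1)\,\partial_x\int\operatorname{Re}(\bar a_\nu b_\nu)\,ds .
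$$

Equations (3.8) and (3.10) give

$$
(\partial_s-3\sigma_\nu\xi_\nu^2\partial_x)\operatorname{Re}(\bar a_\nu b_\nu)=\sigma_\nu\xi_\nu\operatorname{Im}(\bar a_\nu G_\nu).
$$

Integrating in $s$, we obtain

$$
F=-\sum_{\nu\in\Lambda}\frac{(2\sigma_\nu,1)}{3\xi_\nu}\operatorname{Im}\int\bar a_\nu G_\nu\,ds.
$$

The integral $\int\bar a_\nu(3\partial_x^2+1)a_\nu\,ds$ is real, because $\partial_x^2a_\nu$ is a real multiple of $\partial_s^2a_\nu$. The term $|a_\nu|^2\,\mathsf T(e_\nu,e_\nu,[V_1]_0)$ is also real. So only the regular part of $V_1$ contributes. Putting $\nu_0=-\nu$, we find

$$
F=\sum\frac{(2\sigma_{\nu_0},1)}{3\xi_{\nu_0}}\;\gamma\;\operatorname{Im}\int a_{\nu_0}a_{\nu_1}a_{\nu_2}a_{\nu_3}\,ds. \tag{3.11}
$$

The sum runs over ordered quadruples in $\Lambda$ with $\nu_0+\nu_1+\nu_2+\nu_3=0$ and $(\omega,\xi):=\nu_2+\nu_3\ne0$. By (3.9) and the symmetry of $\mathsf T$,

$$
\gamma=Q(e_{\nu_0},e_{\nu_1})\cdot\frac{\xi(\omega J+\xi^3)}{\xi^6-\omega^2}Q(e_{\nu_2},e_{\nu_3})
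=\frac{\xi\,[\omega(p+q)+\xi^3(pq+1)]}{4(\xi^6-\omega^2)}, \tag{3.12}
$$

where $p=\sigma_{\nu_0}+\sigma_{\nu_1}$ and $q=\sigma_{\nu_2}+\sigma_{\nu_3}$. Thus $\gamma$ depends only on the splitting of the quadruple into two pairs.

**The resonant quadruples.** Consider a quadruple in $\Lambda$ with sum zero. For $k\in\{1,\alpha,\beta\}$, let $n_k$ be the number of its wavenumbers equal to $k$, minus the number equal to $-k$. Since $d$ is irrational, $n_\alpha=n_\beta$ and $n_1=-2n_\alpha$.

If all $n_k$ vanish, the wavenumbers are $k,-k,k',-k'$, and the corresponding signs satisfy

$$
(\sigma_0-\sigma_1)k^3+(\sigma_2-\sigma_3)k'^3=0.
$$

Either both brackets vanish, or $k=k'$, $\sigma_0=\sigma_3$ and $\sigma_1=\sigma_2$. In both cases the quadruple consists of two opposite pairs. The product of the amplitudes is then real and does not contribute to (3.11).

Otherwise, up to order and an overall sign, the wavenumbers are $(-1,-1,\alpha,\beta)$. The frequency condition is $\sigma_2\alpha^3+\sigma_3\beta^3=\sigma_0+\sigma_1$. By (3.6), the signs are $(\sigma,\sigma,\sigma,-\sigma)$ with $\sigma=\pm1$. Call this quadruple $\mathcal Q_\sigma$.

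**The interaction coefficient.** Formula (3.12) is unchanged when $\omega,p,q$ all change sign, so it suffices to consider $\mathcal Q_+$. Each of its three splittings has $\{p,q\}=\{2,0\}$.

The splitting that pairs the two equal phases has $(\omega,\xi)=\pm(2,2)$, which gives $\gamma=\frac1{10}$.

The other two have $(\omega,\xi)=\pm(\omega_*,d)$, where $\omega_*=\alpha^3-1=1+3d^2\in(1,\frac43)$. Both give

$$
\gamma_*=-\frac{d(2\omega_*+d^3)}{4(\omega_*^2-d^6)}<-\frac d{2\omega_*}<-\frac{9}{80}.
$$

The sum over the three splittings is therefore

$$
\Gamma=\tfrac1{10}+2\gamma_*<0.
$$

Now label the four members of $\mathcal Q_\sigma$. For each choice of $\nu_0$, the six orderings of the other three members produce each splitting twice. Each ordered quadruple is also produced twice, because two members coincide. Finally, $-\mathcal Q_\sigma$ contributes the same amount as $\mathcal Q_\sigma$.

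Hence the vector multiplying $\operatorname{Im}\int\prod_{\nu\in\mathcal Q_\sigma}a_\nu\,ds$ in (3.11) is

$$
c_\sigma=\frac{2\Gamma}3\Big(2\sigma\big(-2+\tfrac1\alpha-\tfrac1\beta\big),\ -2+\tfrac1\alpha+\tfrac1\beta\Big)
=\frac{4\Gamma}{3(1-d^2)}\big(-2\sigma(1+d-d^2),\ d^2\big).
$$

The vectors $c_+$ and $c_-$ are linearly independent. When the amplitudes from (3.7) are inserted, the factors $e^{\pm i\pi/3}$ cancel. We obtain

$$
F(x)=c_+I(x)-c_-I(-x),\qquad 0\le x\le L, \tag{3.13}
$$

$$
I(x)=\operatorname{Im}\int\overline{f_1\big(s+\tfrac x3\big)}^{\,2}\,f_\alpha\big(s+\tfrac x{3\alpha^2}\big)\,\overline{f_\beta\big(s-\tfrac x{3\beta^2}\big)}\,ds.
$$

In particular, $F$ does not depend on $B$. Let $\mathcal F$ be the set of all functions (3.13). Scaling $f_\beta$ shows that it is invariant under real multiples.

**Proof of (a).** Let $0<|x_0|<L$. Choose $f_1$, $-if_\alpha$ and $f_\beta$ to be narrow nonnegative bumps, positive at $x_0/3$, $x_0/(3\alpha^2)$ and $-x_0/(3\beta^2)$ respectively. Then $I\ge0$, $I(x_0)>0$, and $I$ is supported arbitrarily close to $x_0$.

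Both signs of $x_0$ are allowed. A continuous $\phi$ orthogonal to $\mathcal F$ therefore satisfies $c_+\cdot\phi=c_-\cdot\phi=0$ on $(0,L)$. So $\phi=0$.

**The parameter $\lambda$.** Choose a triple $(f_1,f_\alpha,f_\beta)$ for each $F_i$, and multiply its last member by $\lambda_i$. Translate the $n$ triples far apart in $s$, and add them. The cross terms in $I$ vanish for $|x|\le L$, so the resulting force is $F_\lambda$. We use this triple from now on. All coefficients in the construction are polynomial in $\lambda$.

### 3.4. Boundary layers

A *layer* is a real finite sum of terms $c(s)X^me^{i\omega\Theta+zX}$, with $c\in C_c^\infty(\mathbb R;\mathbb C^2)$ and $\operatorname{Re}z<0$. If the right-hand side is a layer, the equation $\mathcal L_0Z=(\text{right-hand side})$ has a layer solution, since it reduces to ODEs in $X$ with constant coefficients.

**Leading order at $x=0$.** Put $j=e^{2\pi i/3}$ and

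$$
Y(X)=e^{-i\pi/3}\big(e^{iX}-e^{ijX}\big).
$$

Then $Y'''=-iY$, $Y(0)=0$ and $Y'(0)=\sqrt3$. Define the layer $Z_0$ by

$$
V_0|_{x=0}+Z_0=(\eta_0,v_0):=\sum_kf_k(s)e^{ik^3\Theta}\big[Y(kX)e_++\overline{Y(kX)}e_-\big]+\text{c.c.}
$$

We have $\mathcal L_0Z_0=0$, and $\eta_0=v_0=\partial_X\eta_0=0$ at $X=0$.

**Next order at $x=0$.** Choose a layer $Z_1$ with

$$
\mathcal L_0Z_1+\partial_sZ_0+\partial_X\big(2Q(V_0|_{x=0},Z_0)+Q(Z_0,Z_0)\big)=0, \tag{3.14}
$$

and write $V_1|_{x=0}+Z_1=(\eta_1,v_1)$. At this order, the errors in the boundary conditions are the values at $x=X=0$ of

$$
\eta_1,\qquad v_1,\qquad \partial_X\eta_1+(1,0)\cdot\partial_xV_0. \tag{3.15}
$$

We first remove their nonzero frequencies in $\Theta$. For $\omega\ne0$, let $\xi$ be the real cube root of $\omega$. Let $\zeta_\pm$ be the cube root of $\pm\omega$ in the open upper half-plane. The functions

$$
e^{i\omega\Theta}\big(c_1e^{i\xi X}e_++c_2e^{i\zeta_+X}e_++c_3e^{i\zeta_-X}e_-\big)
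$$

lie in the kernel of $\mathcal L_0$. Their data $(\eta,v,\partial_X\eta)$ at $X=0$ can be prescribed arbitrarily, because $\xi\ne\zeta_+$.

We choose coefficients $c_l(s)$ that cancel the frequency $\omega$ in (3.15), with conjugate choices at $-\omega$. We add the two decaying terms to $Z_1$. We add the first term to $V_1$, with amplitude $c_1(s+x/(3\xi^2))$. This preserves (3.3), (3.10) and (3.14). The quantities (3.15) are now independent of $\Theta$.

**The third quantity in (3.15) is in fact zero.** Let $\mathsf m$ denote the mean in $\Theta$. We have $\mathsf mV_0=\mathsf mZ_0=0$. Add (3.14) to the last equation of (3.3) at $x=0$, and take the mean of the second component. This gives

$$
\partial_X^3\,\mathsf m\eta_1+\tfrac12\partial_X\,\mathsf m(v_0^2)=0,\qquad 
\mathsf m(v_0^2)=8\sum_k|f_k(s)|^2\big(\operatorname{Re}Y(kX)\big)^2.
$$

For a finite exponential sum, put $\mathcal I(\sum c_ze^{zX})=\sum_{z\ne0}c_z/z$. Write $\mathsf m(v_0^2)=\sum c_ze^{zX}$. Since $\mathsf m\eta_1$ is bounded for $X\ge0$, it differs from $-\frac12\sum_{z\neq0}c_zz^{-2}e^{zX}$ by a constant. Therefore

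$$
\partial_X\,\mathsf m\eta_1|_{X=0}=-\tfrac12\,\mathcal I\big(\mathsf m(v_0^2)\big).
$$

Direct computation gives

$$
\mathcal I(|Y|^2)=-2\operatorname{Re}\frac1{i(j-1)}-\frac1{\sqrt3}=0,\qquad 
\mathcal I(Y^2)=\frac1{ij}\Big(\frac12-\frac2{1+j}+\frac1{2j}\Big)=\frac3{2i}.
$$

Now $2(\operatorname{Re}Y)^2=|Y|^2+\operatorname{Re}(Y^2)$, and $\mathcal I$ commutes with complex conjugation. Hence $\mathcal I((\operatorname{Re}Y)^2)=0$. Rescaling $X$ only multiplies $\mathcal I$ by a constant, so the claim follows.

**The end $x=L$.** Put $\tilde X=(x-L)/h\le0$. The profiles $V_l(s,L,\Theta,L/h+\tilde X)$ have coefficients that are bounded, with all their derivatives, uniformly in $h$.

For $\omega\ne0$, the kernel of $\mathcal L_0$ contains one exponential along $e_+$ and one along $e_-$ that decay as $\tilde X\to-\infty$. These can cancel any Dirichlet data. We thus obtain layers $\tilde Z_0,\tilde Z_1$ in the variable $-\tilde X$, with uniformly bounded coefficients, such that:

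- $\mathcal L_0\tilde Z_0=0$, and the analogue of (3.14) holds;
- at $x=L$, we have $V_0+\tilde Z_0=0$, and $V_1+\tilde Z_1$ is independent of $\Theta$.

No Neumann condition is required at $x=L$.

### 3.5. Proof of (b)

Fix a smooth function $\chi$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1)$. Evaluate all profiles and layers in the original variables $(t,x)$, and put

$$
W^\sharp=V-B+\chi\big(\tfrac{2x}L\big)(h^{-1}Z_0+Z_1)+\chi\big(\tfrac{2(L-x)}L\big)(h^{-1}\tilde Z_0+\tilde Z_1).
$$

Only finitely many transport speeds were used, and they do not depend on $B$ or $\lambda$. So $V-B$ and the layers vanish for $s$ outside a compact interval independent of $B,h,\lambda$. After translating the $f_k$, we may assume that this interval lies in $(0,R)$.

**The interior residual.** Set $\rho^{\rm i}=\mathcal P(V)-\mathcal P(B)=h^{-1}\mathcal R+O(1)$. It satisfies (3.1), and

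$$
h^{-1}\int\rho^{\rm i}\,dt=\int_0^R\mathcal R(s,x,s/h,x/h)\,ds+O(h).
$$

By the Riemann–Lebesgue lemma, the contribution of each nonzero phase tends weakly to zero. This proves (3.2).

**The layer residual.** Consider $\mathcal P(B+W^\sharp)-\mathcal P(V)$ for $x\le L/2$. The terms of order $h^{-4}$ vanish. Those of order $h^{-3}$ vanish by (3.14), up to the error $V_0-V_0|_{x=0}=O(hX)$. The errors due to the cutoff are exponentially small. What remains is $O(h^{-2}e^{-cx/h})$ for some $c>0$. The same argument applies near $L$.

**The last correction.** Let $p_0(t)$ and $p_L(t)$ be the values of $W^\sharp$ at $0$ and $L$. Let $q_0(t)$ be the first component of $W_x^\sharp(t,0)$.

By Section 3.4, each of $p_0,p_L$ is a function of $s$ plus a trace of $hV_2$. Also, the terms of orders $h^{-2}$ and $h^{-1}$ in $q_0$ vanish. Hence

$$
|p_0|+|p_L|+|q_0|\le C_B,\qquad |p_0'|+|p_L'|\le C_Bh^{-2},\qquad |q_0'|\le C_Bh^{-3}.
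$$

Define

$$
W=W^\sharp-p_0(t)\,\chi\Big(\frac x{h^{2/3}}\Big)-p_L(t)\,\chi\Big(\frac{L-x}{h^{2/3}}\Big)-q_0(t)\,x\,\chi\Big(\frac xh\Big)(1,0).
$$

Then $W$ satisfies (1.2) exactly.

The correction $W-W^\sharp$ is $O(1)$ and is supported in $\{r(x)\le h^{2/3}\}$. Its $x$-derivative is $O(h^{-2/3})$, and its image under $\mathcal L$ is $O(h^{-2})$. Since $W^\sharp=O(h^{-1})$ and $W_x^\sharp=O(h^{-2})$, the correction changes $\mathcal P$ by $O(h^{-2})$ on that set. Thus $\rho^{\rm b}=\mathcal P(B+W)-\mathcal P(V)$ satisfies (3.1).

Finally, $V_0$, $Z_0$ and $\tilde Z_0$ do not depend on $B$. So $|W|\le M/h$ for small $h$, with $M$ independent of $B$. ∎

## 4. The effect of a pulse on a solution

Fix $F_1,\dots,F_n$, and let $R,M,B,W$ be as in Proposition 4. Let $\bar U$ be a solution with zero input on $[0,t_0]$, where $t_0\le1$, and put $\kappa=\sup_t\|\bar U(t)\|$. In this section, constants $C$ may depend on $L,R,M,\kappa$, but **not on $B,h,\lambda$**.

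Let $U$ be the solution with initial state $\bar U(0)$ and input

$$
u_{h,\lambda}(t)=(1,1)\cdot W_x(t,L).
$$

Set $D=U-\bar U-W$. It has zero initial state and zero input, and

$$
-\mathcal LD=\rho^{\rm i}+\rho^{\rm b}+2\partial_xQ(W,\bar U-B+D)+\partial_xQ(2\bar U+D,D).
$$

Write $-D=D_1+D_2+D_3+D_4$ for the four corresponding Duhamel integrals.

By (3.1), the $L^1_tL^2_x$ norms of $\rho^{\rm i}$ and $\rho^{\rm b}$ have sum at most $C_B'h^{1/3}$, for some constant $C_B'$. Put

$$
\delta=\sup_{t\le Rh^2}\|\bar U(t)-B\|+C_B'h^{1/3}.
$$

**Lemma 5.** *There is $\delta_0>0$, independent of $B$, such that the following holds when $h$ is small and $\delta\le\delta_0$. The solution $U$ exists on $[0,t_0]$, and on that interval*

$$
\|D\|+\|D_1+D_2+D_3\|\le C\delta,\qquad \|D_1\|\le C_Bh. \tag{4.1}
$$

*Moreover, let $m\in\{0,1\}$ and $\phi\in H_0^m$ with $\|\phi\|_{H^m}\le1$. Then*

$$
|\langle D_2(t),\phi\rangle|\le C_Bh^{4/3}t^{\frac m2-\frac34},\qquad 
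|\langle D_3(t),\phi\rangle|\le C\delta h\,t^{\frac m2-\frac12}\qquad(t\ge2Rh^2), \tag{4.2}
$$

$$
|\langle D_4(t),\phi\rangle|\le C(\kappa+\delta)\int_0^t(t-t')^{\frac m2-\frac34}\|D(t')\|\,dt'\qquad(t\geq 0). \tag{4.3}
$$

*Proof.* We work on the maximal interval where $U$ exists and $\|D\|\le1$. For $t\le Rh^2$, estimate (2.6) and the bound $|W|\le M/h$ give

$$
\|D(t)\|\le\delta+\frac Ch\int_0^t\frac{\delta+\|D(t')\|}{(t-t')^{1/2}}\,dt'+C\int_0^t\frac{\|D(t')\|}{(t-t')^{3/4}}\,dt'.
$$

For $s\le R$, the function $y(s)=\|D(h^2s)\|$ therefore satisfies

$$
y(s)\le C\delta+C\int_0^s(s-s')^{-3/4}y(s')\,ds'.
$$

Gronwall's lemma gives $\|D\|\le C\delta$ for $t\le Rh^2$. It follows that $\|D_1+D_2+D_3\|\le C\delta$ for these times.

The latter bound persists for later times, because the three sources vanish and $S$ is a contraction. A second application of Gronwall's lemma gives $\|D\|\le C\delta$ on the whole maximal interval. If $C\delta_0<1$, that interval is $[0,t_0]$. The bound on $D_1$ follows from (3.1).

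For $t'\le Rh^2\le t/2$, the function $S(t-t')^*\phi$ vanishes at both endpoints. By (2.5), it is bounded pointwise by $Cr(x)t^{\frac m2-\frac34}$. Since

$$
\iint r(x)|\rho^{\rm b}|\,dx\,dt'\le C_Bh^{4/3},
$$

the estimate for $D_2$ follows.

For $D_3$ and $D_4$, integrate by parts in $x$ and apply (2.5), using

$$
\int\|Q(W,\bar U-B+D)\|\,dt'\le C\delta h,\qquad \|Q(2\bar U+D,D)\|_{L^1}\le C(\kappa+\delta)\|D\|. \qquad∎
$$

## 5. Global approximate null controllability

**Lemma 6.** *Let $U^*\in L^2\setminus\{0\}$ and $K>0$. There are a time $t>0$ and an input such that the solution starting from $U^*$ exists on $[0,t]$ and satisfies*

$$
E(U(t))<E(U^*)-Kt.
$$

*Proof.* Let $\bar U$ be the solution from $U^*$ with zero input, on an interval $[0,t_0]$ with $t_0\le1$. The nonlinear term in (2.4) is at most $C\|\bar U\|^{3/2}\|\bar U_x\|^{3/2}$. By Young's inequality, there is $C_0$ such that

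$$
E(\bar U(t))+\frac1L\int_0^t\|\bar U_x\|^2\le E(U^*)+C_0t\qquad(0\le t\le t_0). \tag{5.1}
$$

If $\bar U$ satisfies the conclusion at some time, we are done. Otherwise (5.1) gives $\int_0^t\|\bar U_x\|^2\le L(K+C_0)t$ for all $t\le t_0$. There is then a sequence of times $h\to0$ along which $\bar U(h)$ is bounded in $H_0^1$. We restrict $h$ to this sequence.

In particular $U^*\in H_0^1$. The functions $\phi_h=w\bar U(h)$ are bounded in $H_0^1$, and they converge in $L^2$ to the nonzero continuous function $\phi_0=wU^*$.

By Proposition 4(a), we can choose $F\in\mathcal F$ with

$$
2\langle F,\phi_0\rangle\ge K+C_0+2.
$$

Apply Proposition 4(b) with $n=1$, $F_1=F$ and $\lambda=1$. This fixes $R$ and $M$.

Let $0<\varepsilon<\min(1,\delta_0/2)$, and choose $B\in C_c^\infty$ with $\|B-U^*\|\le\varepsilon$. For small $h$ we have $\delta\le2\varepsilon$ and $2Rh^2\le h\le t_0$. So Lemma 5 applies. We evaluate the solution at time $t=h$, when the pulse has ended. Below, $C$ is independent of $\varepsilon$ and $B$.

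For $h$ small enough, depending on $\varepsilon$ and $B$,

$$
\|(D_1+D_2+D_3)(t)\|\le C\varepsilon h^{5/4}t^{-3/4}\qquad(0<t\le h).
$$

For $t\le2Rh^2$, this follows from (4.1). For $2Rh^2\le t\le h$, it follows from the bound

$$
C_Bh+C_Bh^{4/3}t^{-3/4}+C\varepsilon ht^{-1/2}
$$

given by (4.1) and (4.2). By (4.3) with $m=0$ and Gronwall's lemma,

$$
\|D(t)\|\le C\varepsilon h^{5/4}t^{-3/4}\quad(0<t\le h),\qquad\text{so}\qquad E(D(h))\le C\varepsilon^2h. \tag{5.2}
$$

Next use (4.2) and (4.3) with $m=1$, together with (5.2). They give

$$
|\langle(D_2+D_3+D_4)(h),\phi_h\rangle|\le C_Bh^{13/12}+C\varepsilon h+C\varepsilon h^{5/4}.
$$

Since $\sup_{t\le h}\|S(t)^*\phi_h-\phi_0\|\to0$, properties (3.1) and (3.2) give

$$
\langle D_1(h),\phi_h\rangle=h\langle F,\phi_0\rangle+o(h).
$$

We have $U(h)=\bar U(h)+D(h)$. Combining the estimates with (5.1), we conclude that

$$
\begin{aligned}
E(U(h))&=E(\bar U(h))+2\langle D(h),\phi_h\rangle+E(D(h))\\
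&\le E(U^*)-(K+2)h+C\varepsilon h+o(h).
\end{aligned}
$$

Choose $\varepsilon$ with $C\varepsilon\le1$, then $B$, and finally $h$ small. ∎

**Proposition 7.** *Let $U^0\in L^2$ and $T,\varepsilon>0$. Some input steers $U^0$, in time at most $T$, to a state of norm less than $\varepsilon$.*

*Proof.* Put $E_0=E(U^0)+1$ and $K=2E_0/T$. Let $\mathcal T$ be the set of times $t\ge0$ at which some state $U'$ with

$$
E(U')+Kt<E_0
$$

can be reached from $U^0$. Then $0\in\mathcal T$, and $t^*:=\sup\mathcal T\le T/2$.

Take $t_n\in\mathcal T$ with $t_n\to t^*$, and let $U_n'$ be corresponding states. They are bounded, so a subsequence converges weakly to some $U^*$. By weak lower semicontinuity, $E(U^*)+Kt^*\le E_0$.

Suppose that $U^*\ne0$. Take the time $t>0$, the input and the solution $U$ given by Lemma 6, and apply the same input to $U_n'$. By Lemma 3, the resulting solutions $U_n$ exist on $[0,t]$ for large $n$, and

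$$
E(U_n(t))+K(t_n+t)\longrightarrow E(U(t))+Kt+Kt^*<E_0.
$$

Thus $t_n+t\in\mathcal T$ for large $n$. This contradicts the definition of $t^*$.

Hence $U^*=0$. Apply the zero input to $U_n'$ for time $T/2$. By Lemma 3, the solutions exist for large $n$, and their final states tend strongly to $0$. ∎

## 6. Local exact null controllability at every length

**Proposition 8.** *For all $L,T>0$ there is $\varepsilon>0$ such that every $U^0$ with $\|U^0\|<\varepsilon$ can be steered to $0$ in time at most $T$.*

*Proof.* We may assume $T\le1$.

**Step 1: the linear problem.** For $\phi\in D(A^*)$, write $(\theta,\psi)(t)=S(t)^*\phi$. Then $\psi_x(t,L)=\theta_x(t,L)$, and integration by parts gives

$$
\langle\mathcal K_\tau u,\phi\rangle=\int_0^\tau u(t)\,\theta_x(\tau-t,L)\,dt,\qquad 
\frac d{dt}\|S(t)^*\phi\|^2=-2\theta_x(t,L)^2.
$$

It follows that

$$
2\mathcal K_\tau\mathcal K_\tau^*=\mathrm{Id}-S(\tau)S(\tau)^*.
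$$

Since $S(\tau)$ is compact, the space

$$
N_\tau=\ker\mathcal K_\tau^*=\{\phi:\ \|S(\tau)^*\phi\|=\|\phi\|\}
$$

has finite dimension, and the range of $\mathcal K_\tau$ is $N_\tau^\perp$.

The spaces $N_\tau$ are nonincreasing in $\tau$. We can therefore fix $0<\tau<\tau'\le T$ with $N_\tau=N_{\tau'}=:N$. Put $t_1=\tau'-\tau$, and let $\Pi$ be the orthogonal projection onto $N$.

By the implicit function theorem, every small state $U'$ can be steered in time $\tau$ to a state $\Psi(U')\in N$, where

$$
\Psi\in C^1,\qquad \Psi(0)=0,\qquad \Psi'(0)=\Pi S(\tau).
$$

If $N=\{0\}$, we are done. Assume that $n=\dim N\ge1$.

**Step 2: choice of the pulses.** The vectors $\Pi S(\tau')F$, with $F\in\mathcal F$, span $N$. To see this, let $\phi\in N$ be orthogonal to all of them. The continuous function $S(\tau')^*\phi$ vanishes by Proposition 4(a). Its norm equals $\|\phi\|$, so $\phi=0$.

Choose $F_1,\dots,F_n\in\mathcal F$ so that $\Xi\lambda:=\Pi S(\tau')F_\lambda$ defines an isomorphism from $\mathbb R^n$ onto $N$.

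Apply Lemma 5 with $\bar U=0$, $B=0$ and $t_0=t_1$. Then $\kappa=0$ and $\delta=O(h^{1/3})$. All the following estimates are uniform for $|\lambda|\le1$.

By (4.1) and (4.2), $\|(D_1+D_2+D_3)(t)\|\le Cht^{-3/4}$ on $(0,t_1]$. Gronwall's lemma gives $\|D(t)\|\le Cht^{-3/4}$. Then (4.2) and (4.3) yield

$$
\|(D_2+D_3+D_4)(t_1)\|=O(h^{4/3}).
$$

Norm continuity of $S$ at $t_1$, compactness of $S(t_1)$ and (3.2) give $D_1(t_1)=hS(t_1)F_\lambda+o(h)$ in $L^2$. The solution from $0$ with input $u_{h,\lambda}$ therefore satisfies

$$
\Psi(U(t_1))=-h\,\Xi\lambda+o(h). \tag{6.1}
$$

**Step 3: a fixed point.** Let $U(t;U^0,u)$ denote the solution with data $(U^0,u)$. On the closed unit ball of $\mathbb R^n$, consider the map

$$
\lambda\longmapsto\lambda+h^{-1}\,\Xi^{-1}\Psi\big(U(t_1;U^0,u_{h,\lambda})\big).
$$

By (6.1), we can fix $h$ so small that, for $U^0=0$, its values have norm at most $\frac12$.

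The inputs $u_{h,\lambda}$ form a compact subset of $L^2(0,t_1)$. By continuous dependence, for all small $U^0$ the map is still defined and continuous, and it sends the ball into itself. Brouwer's theorem gives a fixed point $\lambda$, at which

$$
\Psi\big(U(t_1;U^0,u_{h,\lambda})\big)=0.
$$

Thus $U^0$ is steered to $0$ in time $t_1+\tau\le T$. ∎

## 7. Proof of Theorem 1

Apply Proposition 7 and then Proposition 8, each with time $T/4$. Together they steer any state to $0$ in time at most $T/2$. The zero input keeps the state at $0$ afterwards.

Let $U^-$ and $U^+$ be such solutions on $[0,T/2]$, starting from $(\eta^0,v^0)$ and from $\Sigma(\eta^1,v^1)$ respectively. Define

$$
U(t)=\begin{cases}U^-(t),&0\le t\le T/2,\\ \Sigma U^+(T-t),&T/2\le t\le T.\end{cases}
$$

By (2.3), $U\in\mathcal X_T$ solves (1.1)–(1.2), and its trace $g=v_x(\cdot,L)$ belongs to $L^2(0,T)$. It satisfies $U(0)=(\eta^0,v^0)$ and $U(T)=(\eta^1,v^1)$. ∎

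## References

1. A. Agrachev, A. Sarychev, *Navier–Stokes equations: controllability by means of low modes forcing*, J. Math. Fluid Mech. 7 (2005).
2. J. L. Bona, M. Chen, J.-C. Saut, *Boussinesq equations and other systems for small-amplitude long waves in nonlinear dispersive media I*, J. Nonlinear Sci. 12 (2002).
3. R. A. Capistrano-Filho, E. Cerpa, F. A. Gallego, *Rapid exponential stabilization of a Boussinesq system of KdV–KdV type*, arXiv:2104.09636.
4. R. A. Capistrano-Filho, B. Chentouf, V. H. Gonzalez Martinez, J. R. Muñoz, *Exponential boundary stabilization of the KdV–KdV system with time-varying delay: the nonlinear case*, arXiv:2611.24756.
5. R. A. Capistrano-Filho, F. A. Gallego, *Asymptotic behavior of Boussinesq system of KdV–KdV type*, arXiv:1709.06192.
6. R. A. Capistrano-Filho, A. F. Pazoto, L. Rosier, *Control of a Boussinesq system of KdV–KdV type on a bounded interval*, ESAIM Control Optim. Calc. Var. 25 (2019), article 58; arXiv:1709.09924.
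7. E. Cerpa, *Exact controllability of a nonlinear Korteweg–de Vries equation on a critical spatial domain*, SIAM J. Control Optim. 46 (2007), 877–899.
8. E. Cerpa, E. Crépeau, *Boundary controllability for the nonlinear Korteweg–de Vries equation on any critical domain*, Ann. Inst. H. Poincaré Anal. Non Linéaire 26 (2009), 457–475.
9. M. Chapouly, *Global controllability of a nonlinear Korteweg–de Vries equation*, Commun. Contemp. Math. 11 (2009).
10. J.-M. Coron, *Control and Nonlinearity*, American Mathematical Society, 2007.
11. J.-M. Coron, E. Crépeau, *Exact boundary controllability of a nonlinear KdV equation with critical lengths*, J. Eur. Math. Soc. 6 (2004), 367–398.
12. J.-M. Coron, A. Koenig, H.-M. Nguyen, *On the small-time local controllability of a KdV system for critical lengths*, J. Eur. Math. Soc. 26 (2024), 1193–1253.
13. I. Ekeland, *On the variational principle*, J. Math. Anal. Appl. 47 (1974).
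14. D. Henry, *Geometric Theory of Semilinear Parabolic Equations*, Lecture Notes in Math. 840, Springer, 1981.
15. J.-L. Joly, G. Métivier, J. Rauch, *Resonant one dimensional nonlinear geometric optics*, J. Funct. Anal. 114 (1993).
16. J.-L. Lions, E. Magenes, *Non-Homogeneous Boundary Value Problems and Applications I*, Springer, 1972.
17. J. Niu, S. Xiang, *Small-time local controllability of a KdV system for all critical lengths*, arXiv:2501.13640.
18. L. Rosier, *Exact boundary controllability for the Korteweg–de Vries equation on a bounded domain*, ESAIM Control Optim. Calc. Var. 2 (1997), 33–55.
19. Y. Zhuo, Z. Liu, *Obstructions to local null controllability of the KdV equation at all critical lengths*, arXiv:2612.11055.
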